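\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,microtype}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\sq}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
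\newcommand{\End}{\operatorname{End}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Rep}{\operatorname{Rep}}
\title{Finite-depth commuting squares are torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom

\begin{abstract}
We describe all nondegenerate commuting squares with prescribed corners and connected inclusion graphs that produce a finite-depth subfactor. No bound on the depth is assumed. Up to isomorphism, they are exactly the torsion points of finitely many tori of commuting squares, and these tori are defined over a single number field $K$. Hence each such square is defined over a cyclotomic extension of $K$, and only finitely many can be defined over number fields of bounded degree.

For spin models, the dephased complex Hadamard matrices of a given order whose subfactor has finite depth are the torsion points of finitely many affine families. In prime order there are only finitely many.
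\end{abstract}
\maketitle

\section{Introduction}

A commuting square is specified by finitely many matrices, but the depth of its subfactor is a property of an infinite tower. It is usually hard to tell which members of a family of commuting squares have finite depth. We show that the answer always has the same form. We begin with the terminology.

A quadrilateral of finite-dimensional $C^*$-algebras with a faithful normalized trace,
\[
 \sq=\left(\begin{array}{ccc}
 A_{1,0}&\subset&A_{1,1}\\
 \cup&&\cup\\[-2pt]
 A_{0,0}&\subset&A_{0,1}
 \end{array},\,\tau\right),
\]
is a \emph{commuting square} in Popa's sense if $E_{A_{1,0}}E_{A_{0,1}}=E_{A_{0,0}}$. All our commuting squares are \emph{nondegenerate}, meaning that $A_{1,0}A_{0,1}$ spans $A_{1,1}$, and have connected inclusion graphs and Markov traces. The basic construction produces a grid $(A_{i,j})$ whose first two columns converge to a subfactor $N\subset M$ of index $\lambda$ \cite{JS}. The \emph{depth} of $\sq$ is that of $N\subset M$.

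The \emph{inclusion data} are the four algebras, with labeled summands, and the four inclusion matrices. We take these matrices to have norm greater than one, since otherwise the data determine the square. Isomorphisms preserve traces and labels. A square is \emph{defined over} a field if, in suitable $*$-matrix units, all four inclusions have coefficients in that field.

Bisch and Nicoar\u{a} proved that for fixed inclusion data and a fixed bound on the depth there are finitely many commuting squares, all defined over one number field \cite[Theorem~1.1]{BN}. Hall and Nicoar\u{a} obtained an explicit count at depth at most two \cite{HN}. Without the depth bound both conclusions fail. In the family of Hadamard matrices of order four with parameter $q\in\T$, the depth is finite exactly when $q$ is a root of unity \cite{Bu}. Our main theorem says that this example is typical.

\begin{theorem}\label{th:main}
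Fix inclusion data. There are a number field $K\subset\C$, finitely many commuting squares $\sq_i$ with these data, integers $r_i\ge0$ and continuous homomorphisms $w_i$ from $\T^{r_i}$ to the unitary group of $A_{0,0}'\cap A_{1,1}$ with the following properties. For $\gamma\in\T^{r_i}$, let $\sq_i(\gamma)$ be obtained from $\sq_i$ by replacing $A_{0,1}$ with $w_i(\gamma)^*A_{0,1}w_i(\gamma)$.
\begin{enumerate}
\item[\textup{(i)}] Every $\sq_i(\gamma)$ is a commuting square. Each isomorphism class arises from at most finitely many pairs $(i,\gamma)$.
\item[\textup{(ii)}] The square $\sq_i(\gamma)$ has finite depth if and only if $\gamma$ has finite order. Every finite-depth commuting square with the given data is isomorphic to some $\sq_i(\gamma)$.
\item[\textup{(iii)}] In suitable matrix units, the coefficients of the inclusions of $\sq_i(\gamma)$ are Laurent polynomials in $\gamma$ over $K$. In particular, every finite-depth commuting square with the given data is defined over $K(e^{2\pi i/m})$ for some $m$.
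\end{enumerate}
\end{theorem}

A bound on the depth cuts out a semialgebraic set of torsion points in each torus, hence a finite set. So Theorem~\ref{th:main} contains \cite[Theorem~1.1]{BN}, whose algebraicity statement we use for (iii). For the vertex models $\sum_j g_j\otimes e_{jj}$ with $g_j\in U(n)$, the theorem is a form of Jordan's theorem that finite linear groups of given degree are abelian up to bounded index.

Here is an outline of the proof. To every commuting square we attach unitaries $W_{a,b}$, which have finite order at finite depth. By Laurent's theorem on torsion points \cite{L}, their eigenvalues vary as exact exponentials along suitable curves in the Zariski closure of the finite-depth locus. The main work is to analyze such a curve at a finite-depth point. Its tangent vector determines an object $E$ of the Drinfeld center. We compute a partition function on the torus in two ways, and equality in the Cauchy--Schwarz inequality forces the braiding of $E$ to be symmetric. A second computation, modeled on the equality case of the Golden--Thompson inequality, shows that the tangent vector is built from commuting operators. It can then be exponentiated to a torus, and a dimension count finishes the proof.

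The finite order of $W_{a,b}$ is an analogue for general squares of the finite order of $W_H$ in \cite[Theorem~1.2]{BN}. The traces involved are close relatives of generalized Frobenius--Schur indicators \cite{NS,FS}, and we compute them with string nets \cite{Ki,LMWW}. The normalization of tangent vectors is that of \cite{N,HN}. The deformations we find resemble the abelian current--current deformations of conformal field theory \cite{CS}.

The first consequence is a converse to the theorem of Bisch and Nicoar\u{a}: the degree of the field of definition controls the depth.

\begin{corollary}\label{cor:degree}
Fix inclusion data and $n\ge1$. Up to isomorphism, only finitely many finite-depth commuting squares with these data can be defined over a number field of degree at most $n$. Their depth is therefore bounded in terms of the data and $n$.
\end{corollary}

At many indices no depth bound is needed even for finiteness.

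\begin{corollary}\label{cor:index}
Fix inclusion data, and suppose that $\lambda/n$ is not an algebraic integer for any composite integer $n$. Up to isomorphism, only finitely many commuting squares with these data produce an irreducible subfactor of finite depth.
\end{corollary}

This applies at the Haagerup and Asaeda--Haagerup indices. It also applies at every prime index, where irreducibility is automatic \cite[Theorem~2.5]{NP}.

A complex Hadamard matrix $H$ of order $d$ gives a spin model commuting square, with middle corners $D_d$ and $d^{-1}HD_dH^*$, where $D_d$ is the diagonal algebra. Its subfactor is irreducible of index $d$. We call $H$ \emph{dephased} if all entries in its first row and column equal one.

\begin{corollary}\label{cor:had}
Fix $d\ge2$. There are finitely many families of dephased complex Hadamard matrices
\[
 \bigl(H^{(i)}_{jk}\,\chi^{(i)}_{jk}(\gamma)\bigr)_{j,k=1}^d,\qquad \gamma\in\T^{r_i},
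\]
with algebraic numbers $H^{(i)}_{jk}$ and characters $\chi^{(i)}_{jk}$, whose members at torsion points are exactly the dephased matrices of order $d$ and finite depth. If $d$ is prime, there are only finitely many dephased matrices of finite depth.
\end{corollary}

Continuous families of Hadamard matrices exist in prime order \cite{Pe}, and Montgomery showed that Petrescu's family of order seven has infinite depth \cite{Mo}. Two questions are not settled here. Our proof gives no bound for the number of tori or for $[K:\Q]$, and it does not decide whether the numbers $H^{(i)}_{jk}$ must be roots of unity.

Section~\ref{sec:torus} introduces the unitaries $W_{a,b}$ and the diagrams used to compute with them. Section~\ref{sec:def} analyzes deformations of a finite-depth square. Theorem~\ref{th:main} is proved in Section~\ref{sec:main} and the corollaries in Section~\ref{sec:app}.

\medskip
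\noindent\textbf{AI Statement.} The arguments and the text were produced by Claude, an AI system.

\section{Connections and diagrams on the torus}\label{sec:torus}

We use Ocneanu's connections \cite[Ch.~11]{EK}. Given orthonormal bases of the multiplicity spaces, a commuting square is encoded by a unitary $u$ from paths through $A_{1,0}$ to paths through $A_{0,1}$. It is \emph{biunitary}: its reflections, normalized by the Perron--Frobenius weights, are also unitary. The biunitary connections form a real algebraic set $\cU$ defined over $\overline\Q\cap\R$. Changes of bases form a compact connected \emph{gauge group}, whose orbits are the isomorphism classes. For a unitary $w\in A_{0,0}'\cap A_{1,1}$, passing from $u$ to $uw$ replaces $A_{0,1}$ by $w^*A_{0,1}w$.

Write $X$ and $Y$ for the horizontal and vertical graphs, $\delta=\sqrt\lambda$ and $\delta'$ for their norms, and $X^a$ for the alternating product of $a$ factors $X$ and $\bar X$. Shadings will be suppressed. An $a\times b$ block of copies of $u$ and its reflections is a unitary $u^{a,b}$ that moves $Y^b$ past $X^a$ and commutes with cups and caps. By Ocneanu compactness \cite[\S5.7]{JS}, $R_a=N'\cap M_{a-1}$ consists of the operators on horizontal paths of length $a$ in the bottom row that $u^{a,1}$ carries to operators on horizontal paths in the top row.

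For even $a,b\ge2$, let $\mathcal T_{a,b}$ be the Hilbert space of closed paths that start at a vertex of $A_{0,0}$ and consist of $a$ horizontal edges followed by $b$ vertical edges. Define a unitary $W_{a,b}(u)$ on $\mathcal T_{a,b}$ by applying $u^{a,b}$ and then moving the base point so that the horizontal edges come first again. Its entries are polynomials in $u$ and $\bar u$, and its characteristic polynomial is gauge invariant.

We use the spherical string diagram calculus given by the Perron--Frobenius weights, as in a graph planar algebra. A diagram on the torus has a value, defined by the usual state sum and invariant under orientation-preserving homeomorphisms \cite{DKR}. Cutting along any essential simple closed curve expresses this value as the trace of an annular operator. For example, $\Tr W_{a,b}$ is the value of two bands $X^a$ and $Y^b$ crossing once.

Now let $u_0$ have finite depth. We use Kawahigashi's theorem \cite[Theorem~3.4]{K}, which builds on work of Sato, in the following form. There is an indecomposable unitary multifusion category $\mathcal E$ whose unit has four simple summands. Let $\cC$ and $\cD$ be its corners on the first two and the last two summands, and let $\cM$ be the $\cC$--$\cD$ corner. The vertices of the four graphs are the simple objects of $\cM$. The graphs describe the functors $m\mapsto Xm$ and $m\mapsto mY$ for objects $X$ and $Y$ that generate $\cC$ and $\cD$, and in a suitable gauge $u_0$ is the associator. Moreover $R_a=\End_\cC(X^a)$.

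The center $\cZ$ of $\mathcal E$ is equivalent to the center of each diagonal corner \cite{KZ}, and it is a unitary modular category \cite{Mu}. Write $\omega$ for the global dimension of these corners, $d(\cdot)$ for dimensions and $\theta$ for the twist. The letter $z$ denotes a simple object of $\cZ$. We have $\sum_z\theta_z^{\pm1}d(z)^2=\omega$ \cite{Mu}, and by Vafa's theorem $\theta^\nu=1$ for some $\nu\ge1$ \cite[\S8.18]{EGNO}.

For $E\in\cZ$, $f\in\Hom_\cC(A,A'E)$ and $g\in\Hom_\cD(EB,B')$, let $f\cdot g$ be the natural transformation
\[
 AmB\xrightarrow{\ f\ }A'EmB\longrightarrow A'mEB\xrightarrow{\ g\ }A'mB',\qquad m\in\cM,
\]
where the middle arrow is the half-braiding.

\begin{lemma}\label{lem:dec}
The map $f\otimes g\mapsto f\cdot g$ is an isomorphism
\[
 \bigoplus_z\Hom_\cC(A,A'z)\otimes\Hom_\cD(zB,B')\longrightarrow\Nat(A-B,\,A'-B').
\]
In particular $\mathcal T_{a,b}\cong\bigoplus_z\Hom(1,X^az)\otimes\Hom(z,Y^b)$. The unitary $W_{a,b}(u_0)$ acts on the summand $z$ by $\theta_z^{\pm1}$, with a sign independent of $z$. Hence $W_{a,b}(u_0)^\nu=1$.
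\end{lemma}
\begin{proof}
By duality we may take $A=B=1$. The target is then
\[
 \bigoplus_m\Hom(m,A'mB')=\Hom_\cC\Bigl(1,A'\otimes\bigoplus_m mB'\bar m\Bigr).
\]
The last sum is the $\cC$-component of the central object induced from $B'$. By adjunction this object is $\bigoplus_z z\otimes\Hom_\cD(z,B')$ \cite[\S9.2]{EGNO}, and the adjunction gives the stated map up to a nonzero weight for each $m$. In the diagram for $f\cdot g$, the operator $W_{a,b}(u_0)$ rotates the $\cC$-layer by a full turn relative to the $\cD$-layer. This twists the $z$-strand once.
\end{proof}

Mark $k$ points of the torus $\R^2/\Z^2$, each with a tangent direction and a label in $\cZ$. For brevity we write $E$ for every label. A \emph{$\cC$-net} $\xi$ is a linear combination of string diagrams for $\cC$ on the torus with one $E$-leg ending at each marked point. A \emph{$\cD$-net} $\eta$ is defined likewise. Superimposing them gives a diagram of functors on $\cM$, in which crossings between the layers are associators and the two legs at a marked point are joined by the half-braiding. Write $(\xi|\eta)$ for its value.

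The marked points are in \emph{standard position} if they lie on a vertical segment at heights $0<q_1<\dots<q_k<1$. Cutting at height zero then turns $\xi$ into an annular diagram with the same object $A$ on both boundary circles. Fill the lower circle with $f\in\Hom_\cC(1,Az)$. Pull the $z$-leg and the $E$-legs up along the segment, crossing other strands by the half-braiding. The result is a morphism $\xi f\in\Hom_\cC(1,AE^kz)$. For each $z$ choose an orthonormal basis of isometries $v:z\to E^kz$ in $\cZ$, each passing through a chain of simple objects $z=z_0,z_1,\dots,z_k=z$ with $z_i\subset Ez_{i-1}$. Put
\[
 \hat\xi(z,v)=\Tr(f\mapsto v^*\,\xi f),\qquad \hat\eta(z,v)=\Tr(g\mapsto(\eta g)\,v),
\]
where $\eta g$ is defined in the same way for $g\in\Hom_\cD(z,B)$.

The following properties are familiar from string-net spaces \cite{Ki}. We give the proof because we need the pairing between the two layers.

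\begin{lemma}\label{lem:nets}
\textup{(i)} In standard position, $(\xi|\eta)=\sum_{z,v}\hat\xi(z,v)\hat\eta(z,v)$.

\textup{(ii)} The formula $\|\xi\|^2=\sum|\hat\xi(z,v)|^2$ extends to all positions of the marked points as a Hilbert seminorm invariant under orientation-preserving homeomorphisms. The same holds for $\cD$-nets, and $|(\xi|\eta)|\le\|\xi\|\,\|\eta\|$.

\textup{(iii)} In standard position, the Dehn twist about a horizontal circle above exactly $i$ marked points multiplies $\hat\xi(z,v)$ by $\theta_{z_i}^{\pm1}$. The half twist of two consecutive points acts through the braiding of the corresponding legs of $v$.
\end{lemma}
\begin{proof}
The annular operator sends $f\cdot g$ to $(\xi f)\cdot(\eta g)$. Decompose $E^kz$ into simple objects and take the trace in the decomposition of Lemma~\ref{lem:dec}. This gives (i).

For (ii), repeat the construction with $\cM$ and $\cD$ both replaced by $\cC$. Conjugating all labels turns a $\cC$-net $\xi$ acting on the left into a net $\bar\xi$ acting on the right, with complex conjugate coordinates. By (i), $\|\xi\|^2=(\xi|\bar\xi)$. This is the value of a diagram on the torus, so it is defined in every position and invariant under homeomorphisms. The inequality follows from (i).

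The twists in (iii) can be undone in the planar diagram $\xi f$. They leave a full twist of the legs $E^iz$, or a crossing of two legs.
\end{proof}

From now on we identify nets whose difference has norm zero. Let $P$ be the orthogonal projection that keeps the coordinates with $\theta_{z_0}=\dots=\theta_{z_k}$. Suppose that $\theta_E=1$, so that tangent directions play no role. By (iii), $P$ is the average over the finite group generated by carrying individual marked points around horizontal circles.

\section{Deformations of a finite-depth commuting square}\label{sec:def}

Let $u_t=u_0(1+ith+O(t^2))$ be a real analytic curve in $\cU$, where $u_0$ has finite depth and $h=h^*$. Call $h$ \emph{harmonic} if it is orthogonal to the gauge orbit in the spherical trace inner product. Write
\[
 u_t^{a,b}=u_0^{a,b}(1+itL_{a,b}+O(t^2)),\qquad L^\circ_{a,b}=\frac1\nu\sum_{l=0}^{\nu-1}W_0^{l}L_{a,b}W_0^{-l},
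\]
where $W_0=W_{a,b}(u_0)$. The eigenvalues of $W_{a,b}(u_t)$ are analytic in $t$, and the derivatives at zero of their arguments are the eigenvalues of $L^\circ_{a,b}$ \cite[Ch.~II]{Kato}. We call these numbers the \emph{frequencies} of $h$.

Call the curve \emph{exponential} if, for all even $a,b\ge2$, each eigenvalue of $W_{a,b}(u_t)$ has the form $\zeta e^{i\ell t}$ near $t=0$. In that case
\begin{equation}\label{eq:exp}
 \Tr\bigl(W_{a,b}(u_t)^l\bigr)=\Tr\bigl(W_0^le^{iltL^\circ_{a,b}}\bigr),\qquad l\in\Z .
\end{equation}

\begin{proposition}\label{prop:key}
Suppose that $h$ is harmonic.
\begin{enumerate}
\item[\textup{(i)}] If $h\ne0$, then $h$ has a nonzero frequency.
\item[\textup{(ii)}] If the curve is exponential, there is a finitely generated subgroup $\Lambda\subset\R$ containing the spectrum of $h$ such that $u_0\chi(h)\in\cU$ for every character $\chi$ of the discrete group $\Lambda$. If $\chi$ has finite order, then $u_0\chi(h)$ has finite depth.
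\end{enumerate}
\end{proposition}

The proof takes four lemmas, in which $h$ is harmonic and nonzero.

Give $\Hom(X,Xz)$ and $\Hom(zY,Y)$ the inner products defined by the normalized traces $\tr$. By Lemma~\ref{lem:dec} there is a Schmidt decomposition $h=\sum_\alpha s_\alpha\,e_\alpha\cdot f_\alpha$ with $s_\alpha>0$, $e_\alpha:X\to Xz_\alpha$ and $f_\alpha:z_\alpha Y\to Y$. Put
\[
 E=\bigoplus_\alpha z_\alpha,\qquad x=\bigoplus_\alpha\sqrt{s_\alpha}\,e_\alpha,\qquad y=\bigoplus_\alpha\sqrt{s_\alpha}\,f_\alpha ,
\]
so that $h=x\cdot y$. Let $\sigma$ be the braiding of $E$ with itself, and let $\sigma_i$ be its action on legs $i$ and $i+1$. A product of $k$ morphisms $X^a\to X^aE$ means their composite $X^a\to X^aE^k$. For $f:X^a\to X^aE^k$ define $\Ex(f)\in\Hom_\cZ(1,E^k)$ by
\[
 \psi\,\Ex(f)=\tr((1\otimes\psi)f),\qquad\psi\in\Hom_\cZ(E^k,1).
\]
We use the dual notation for $Y$.

\begin{lemma}\label{lem:first}
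We have $\theta_E=1$. There are morphisms $\bar x:\bar X\to\bar XE$ and $\bar y:E\bar Y\to\bar Y$ such that
\[
 L_{a,b}=\bx\cdot\by,\qquad\bx=x_1+\dots+x_a,\qquad\by=y_1+\dots+y_b .
\]
Here $x_i$ applies $x$ or $\bar x$ to the $i$th factor and moves $E$ to the right by the half-braiding, and $y_j$ is defined dually. Both partial traces of each of $x,\bar x,y,\bar y$ vanish. The morphism $\kappa=\Ex(x^2)$ is a nondegenerate copairing, and
\[
 \sigma\kappa=\kappa,\qquad\Ex(\bar x^2)=\kappa,\qquad\Ex(y^2)=\Ex(\bar y^2)=\kappa^* .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dec} and the independence of the $f_\alpha$, the equation $f\cdot y=0$ implies $f=0$. The same holds for $x\cdot g=0$.

Differentiate the statement that $u_t^{2,1}$ commutes with the cup $1\to X\bar X$. It shows that the reflected connection has derivative $\bar x\cdot y$, where $-\bar x$ is $x$ rotated by a half turn, with its leg crossing back to the right. The cup $1\to\bar XX$ gives the same conclusion with the opposite half turn. The two results differ by a curl in the $E$-leg. Hence $\theta_Ex=x$, and $\theta_E=1$ by the independence of the $e_\alpha$. The same argument gives $\bar y$. Summing over the sites of the block gives $L_{a,b}$.

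Orthogonality to the four factors of the gauge group says that the partial traces of $h$ over $X$ and over $Y$, on either side, vanish. By the first paragraph, so do those of $x$ and $y$, and hence those of their rotations.

The diagram for $\kappa$ is a loop with two identical legs, so it is invariant under rotation. Since $\theta_E=1$, rotation acts on $\Hom(1,E^2)$ as $\sigma$. Thus $\sigma\kappa=\kappa$. Turning the loop inside out on the sphere gives $\Ex(\bar x^2)=\sigma^{\pm1}\kappa=\kappa$. Likewise $\Ex(\bar y^2)=\Ex(y^2)$.

Let $f^\dagger$ be $f^*$ with its central leg bent back. This operation is antiunitary and $(f\cdot g)^*=f^\dagger\cdot g^\dagger$. So $h=\sum s_\alpha e_\alpha^\dagger\cdot f_\alpha^\dagger$ is a second Schmidt decomposition. It follows that $e_\alpha^\dagger=\sum_\beta U_{\alpha\beta}e_\beta$ and $f_\alpha^\dagger=\sum_\beta\overline{U_{\alpha\beta}}f_\beta$ for a unitary $U$ commuting with $\operatorname{diag}(s_\alpha)$. With respect to standard cups and their adjoints, the coefficients of $\Ex(x^2)$ and $\Ex(y^2)$ are $s_\alpha\overline{U_{\alpha\beta}}/d(z_\alpha)$ and $s_\alpha U_{\alpha\beta}/d(z_\alpha)$. Hence $\kappa$ is nondegenerate and $\Ex(y^2)=\kappa^*$.
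\end{proof}

Let $\xi_k$ be the $\cC$-net consisting of a vertical band $X^a$ with $k$ successive coupons $\bx$. Define $\eta_k$ from $Y^b$ and $\by$ in the same way. The operator $L^\circ_{a,b}$ is the part of $L_{a,b}$ that preserves the eigenspaces of $W_0$. Lemmas~\ref{lem:dec} and~\ref{lem:nets} therefore give
\begin{equation}\label{eq:moment}
 \Tr\bigl(W_0^l(L^\circ_{a,b})^k\bigr)=\sum_{z,v}\theta_z^{\pm l}\,(P\hat\xi_k)(z,v)\,(P\hat\eta_k)(z,v).
\end{equation}
For $\psi\in\Hom_\cZ(1,E^k)$ put $[\psi](z,v)=\Tr(v^*(\psi\otimes1_z))$, using the categorical trace. With subscripts indicating legs, define
\[
 \phi=\kappa_{12}\kappa_{34}+\kappa_{14}\kappa_{23}+\tfrac12(\sigma_2+\sigma_2^{-1})\kappa_{12}\kappa_{34}.
\]

\begin{lemma}\label{lem:wick}
As $a\to\infty$ through even values,
\[
 \omega\delta^{-a}P\hat\xi_2=aP[\kappa]+o(1),\qquad\omega\delta^{-a}P\hat\xi_4=P[\phi_a]+o(1),
\]
where $\phi_a=\frac a2(\Ex(x^4)+\Ex(\bar x^4))+\phi_a'$ and $a^{-2}\phi_a'\to\phi$. The term $\phi_a'$ is a sum of expressions $\sum\Ex(x_{i_1}x_{i_2}x_{i_3}x_{i_4})$, each taken over the six arrangements of a tuple $(i,i,i',i')$ with $i<i'$. The corresponding statements hold for $\eta_2$ and $\eta_4$, with limits $\overline{P[\kappa]}$ and $\overline{P[\phi]}$.
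\end{lemma}
\begin{proof}
Expand $\bx^k$ into monomials. For each set of occupied positions, shift the strands cyclically by an even amount so that the first $n$ are unoccupied, where $n$ is even and $n\ge a/k-3$. This changes the net only by horizontal motions of the marked points, so it does not affect its image under $P$.

Let $f$ be a shifted monomial. By Perron--Frobenius, a simple object $c$ occurs in $X^n$ with multiplicity $\delta^n(d(c)/\omega+O(\epsilon^n))$ for some $\epsilon<1$. Decomposing the first $n$ strands therefore gives
\[
 \Tr\bigl(v^*f\mid\Hom(1,X^az)\bigr)=\omega^{-1}\delta^a\bigl([\Ex(f)](z,v)+O(\epsilon^n)\bigr).
\]
There are $a^k$ monomials, so the terms $O(\epsilon^n)$ add up to $o(1)$.

The diagram for $\psi\,\Ex(f)$ consists of concentric loops on a sphere, with legs attached to a central coupon. Suppose that the first or the last occupied position is occupied only once. Remove the empty loops beyond it and pull the other legs off that loop. A partial trace of $x$ or $\bar x$ appears as a factor, so $\Ex(f)=0$. The remaining monomials have one occupied position, or two positions $i<i'$ that are occupied twice each. The former give $a\kappa$ for $k=2$ and the first term of $\phi_a$ for $k=4$.

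In the latter case, let $i'-i\to\infty$. By the same multiplicity estimate, the normalized empty loops between $i$ and $i'$ converge to a loop labeled $\omega^{-1}\sum_c d(c)c$. Encircling by this loop projects $\Hom_\cC(1,E^2)$ onto $\Hom_\cZ(1,E^2)$ \cite[\S2]{KB}. Hence $\Ex(x_i^2x_{i'}^2)$ and $\Ex(x_{i'}^2x_i^2)$ tend to $\kappa_{12}\kappa_{34}$. Naturality gives $x_ix_{i'}=\sigma^{\pm1}x_{i'}x_i$, with a fixed sign for $i<i'$. So the two nested arrangements tend to $\kappa_{14}\kappa_{23}$, and the two alternating ones to $\sigma_2\kappa_{12}\kappa_{34}$ and $\sigma_2^{-1}\kappa_{12}\kappa_{34}$. The six arrangements thus contribute $2\phi$ in the limit. There are $\binom a2$ pairs of positions, which proves $a^{-2}\phi_a'\to\phi$. For $\eta_k$ use $\Ex(y^2)=\kappa^*$.
\end{proof}

\begin{lemma}\label{lem:sym}
If the curve is exponential, then $\sigma^2=1$.
\end{lemma}
\begin{proof}
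Fix $a$ and $b$. Take positive integers $j_1,j_2$ with $J=j_1j_2-1>0$. Run a band $X^a$ along the closed line of direction $(j_1,1)$ on the torus, and a band $Y^b$ along the line of direction $(1,j_2)$. Place $u_t^{a,b}$ at each of the $J$ crossings, and let $Z_{j_1,j_2}(t)$ be the value.

Number the crossings by $\Z/J$ along the $Y$-band. The $X$-band leads from crossing $n$ to crossing $n+j_1$. Hence $Z_{j_1,j_2}=\Tr(\rho^J)$, where $\rho$ is the unitary on $\mathcal T_{j_1a,b}$ that moves $Y^b$ past one block $X^a$ and shifts the base point accordingly. Since $\rho^{j_1}=W_{j_1a,b}$, the eigenvalues of $\rho$ have the form $\zeta e^{i\ell t}$ with $\zeta^{j_1\nu}=1$. So the germ
\[
 Z_{j_1,j_2}(s/J)=\sum\zeta^{\,j_1j_2-1}e^{i\ell s}
\]
depends on $j_2$ only modulo $\nu$. By symmetry it depends on $j_1$ only modulo $\nu$. For $j>1$ with $j\equiv1\pmod\nu$ and $J=j^2-1$, equation \eqref{eq:exp} now gives
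\begin{equation}\label{eq:helix}
 Z_{j,j}(s/J)=Z_{1,\nu+1}(s/\nu)=\Tr e^{isL^\circ_{a,b}} .
\end{equation}

We compare coefficients of $s^4$ and let $j\to\infty$. The coefficient on the left is $J^{-4}$ times a sum of diagrams in which at most four crossings carry Taylor coefficients of the block. By Lemma~\ref{lem:dec}, each diagram is a pairing of two nets. Each of these is a homeomorphic image of one of finitely many nets, so Lemma~\ref{lem:nets}(ii) bounds the values independently of $j$. The diagrams with fewer than four occupied crossings therefore contribute $O(1/J)$. Thus $\Tr((L^\circ_{a,b})^4)$ is the limit of the mean value of the diagram with $\bx\cdot\by$ inserted at four distinct crossings.

The crossings are the points
\[
 (p,q)=J^{-1}(\beta j+\alpha,\ \alpha j+\beta),\qquad0\le\alpha,\beta<j,\quad(\alpha,\beta)\ne(j-1,j-1),
\]
and they satisfy $\lfloor jq\rfloor=\alpha$ and $\lfloor jp\rfloor=\beta$. Let $\bp$ be the configuration of the four insertions, with heights $q_1<\dots<q_4$. The $\cC$-net is the image of $\xi_4$ under the shear $(p,q)\mapsto(p+\varphi(q),q)$ with $\varphi(q)=jq$.

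More generally, allow any continuous $\varphi$ with $\varphi(0)=0$ and $\varphi(1)\in1+\nu\Z$ that puts the marked points at $\bp$. By Lemma~\ref{lem:nets}(iii), the image of $\xi_4$ depends only on the four integers $\lfloor\varphi(q_i)\rfloor$ modulo $\nu$. Its average over these residues is the image of $P\xi_4$ under any such shear. Call this average $\Xi(\bp)$. It is defined when the heights are distinct, and it is parallel under motions of the points in the square $(0,1)^2$ that preserve the order of the heights. Interchanging the two directions gives a homeomorphic image $\Xi'(\bp)$ of $P\eta_4$. This is parallel under motions that preserve the order of the abscissae.

The value of the diagram depends only on these two orders and on the residues of the four $\alpha$'s and four $\beta$'s. As $j\to\infty$, the positions and the residues become independent and uniformly distributed. With \eqref{eq:moment} we obtain
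\begin{equation}\label{eq:CS}
 (P\xi_4|P\eta_4)=\int_{(0,1)^8}\bigl(\Xi(\bp)\,\big|\,\Xi'(\bp)\bigr)\,d\bp .
\end{equation}
The integrand takes finitely many values, one for each pair of orders.

Multiply \eqref{eq:CS} by $\omega^2a^{-2}b^{-2}\delta^{-a}\delta'^{-b}$ and let $a,b\to\infty$. Keep the notation $\Xi,\Xi'$ for the normalized limits. By Lemma~\ref{lem:wick}, the left side tends to $\|P[\phi]\|^2$, while $\|\Xi(\bp)\|=\|\Xi'(\bp)\|=\|P[\phi]\|$. So equality holds in the Cauchy--Schwarz inequality for every generic $\bp$. This means that $\Xi(\bp)$ is the vector representing the functional $(\,\cdot\,|\Xi'(\bp))$. Consequently $\Xi$ is also parallel along a vertical motion that exchanges the heights of the second and third points.

Move the points horizontally away from standard position, make this exchange, and move them back. The resulting loop is a half twist, and it fixes $\Xi$. In standard position $\Xi$ differs from $P[\phi]$ only by the factor $\theta_z^{\pm1}$. Now take the coordinates with $z=1$. There $z_1$ and $z_3$ have trivial twist, so $P$ is the projection $\Pi$ onto the kernel of $\sigma_1^2-1$ in $\Hom_\cZ(1,E^4)$. We conclude that
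\begin{equation}\label{eq:braid}
 \sigma_2\Pi\phi=\Pi\phi .
\end{equation}

Let $\kappa':E^2\to1$ be the cap inverse to $\kappa$, and let $d=d(E)$. Since $\kappa$ is rotation invariant, closing diagrams with $\kappa$ and $\kappa'$ computes categorical traces. Bending down legs three and four identifies $\Hom(1,E^4)$ with $\End(E^2)$. It sends $\phi$ to $\kappa\kappa'+1+\operatorname{Re}\sigma$, and hence $\Pi\phi$ to $T=\kappa\kappa'+2Q$, where $Q$ is the projection onto $\ker(\sigma-1)$. Applying $\kappa'\otimes\kappa'$ to \eqref{eq:braid} gives $\Tr(\sigma^{\pm1}T)=\kappa'T\kappa$, that is,
\[
 d+2\Tr Q=d^2+2d .
\]
Since $\Tr\sigma=\Tr\theta_E=d$, the positive operator $1+\operatorname{Re}\sigma-2Q$ has trace zero. So $\sigma=-1$ on the complement of $Q$.
\end{proof}

Assume from now on that the curve is exponential. Then $E$ generates a symmetric subcategory of $\cZ$ with trivial twist. By Deligne's theorem it is $\Rep G$ for a finite group $G$ \cite[\S9.9]{EGNO}. De-equivariantization \cite[\S4]{DGNO} gives a unitary multifusion category with an action of $G$, and a faithful unitary tensor functor $\Phi$ from $\mathcal E$ into it, such that
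\[
 \Hom(\Phi A,\Phi B)=\bigoplus_{\pi\in\widehat G}\Hom(A,B\pi)\otimes\pi^*,\qquad\Hom(\Phi A,\Phi B)^G=\Hom(A,B).
\]
The normalized traces extend to faithful $G$-invariant traces. The functor $\Phi$ turns $E$ into a multiple of the unit with trivial half-braiding. Thus $x$ and $y$ become linearly independent families $x^\mu\in\End(\Phi X)$ and $y^\mu\in\End(\Phi Y)$, and
\begin{equation}\label{eq:comp}
 \Phi(h_m)=\sum_\mu x^\mu\otimes1_{\Phi m}\otimes y^\mu .
\end{equation}
The morphism $\bar x$ becomes the family of transposes of the $-x^\mu$. The tensor $\sum x^\mu\otimes y^\mu$ is self-adjoint, by the last step in the proof of Lemma~\ref{lem:first}. We may therefore choose the basis so that the $y^\mu$ are self-adjoint and orthonormal. Then the $x^\mu$ are self-adjoint, $\kappa^*$ is the standard bilinear form, and $\phi^*$ is the sum of the three pairings of four indices.

\begin{lemma}\label{lem:comm}
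The $x^\mu$ commute with each other, and so do the $y^\mu$.
\end{lemma}
\begin{proof}
Let $c_{a,b}$ be the coefficient of $t^4$ in $\Tr W_{a,b}(u_t)$. We compute $c_a=\lim_b b^{-2}\delta'^{-b}c_{a,b}$ in two ways.

Let $\iota_0$ and $\iota_1$ be the isometries that add a $Y$-strand to closed horizontal paths of length $a$ in the two rows. Suppressing the associator, we regard both as maps into $\Nat(-Y,X^a-Y)$. Put $S_t=\iota_1^*u_t^{a,1}\iota_0$. Cutting the torus parallel to the $X$-band gives
\[
 \Tr W_{a,b}(u_t)=\delta'^{\,b}\Tr\bigl((S_t^*S_t)^{b/2}\bigr).
\]
We have $1-S_t^*S_t=D_t^*D_t$ with $D_t=(1-\iota_1\iota_1^*)u_t^{a,1}\iota_0$. By Ocneanu compactness, $\ker D_0$ is $F=\Hom_\cC(1,X^a)$, and $\iota_0f=\iota_1f$ for $f\in F$.

Write $L=L_{a,1}=\bx\cdot y$. The partial traces of $y$ vanish, so $\iota_0^*L\iota_0=0$ and $\iota_1^*L\iota_1=0$. For $f\in F$, the vector $L\iota_0f$ is therefore orthogonal to the ranges of $\iota_0$ and $\iota_1$, and hence to that of $D_0$. The derivative of $D_tf$ at zero is $iL\iota_0f$. In the closed diagram for its squared norm, the sum over the region between the two layers projects onto central morphisms. So the squared norm is $\langle\Delta f,f\rangle$, where $\Delta=\kappa^*\bx^2\in\End_\cC(X^a)$.

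It follows that the eigenvalues of $S_t^*S_t$ issuing from $1$ are $1-\ell t^2+O(t^3)$, where $\ell$ runs over the eigenvalues of $\Delta$ on $F$. The other eigenvalues start in $[0,1)$ and do not contribute to the limit. Hence $c_a=\frac18\Tr(\Delta^2|F)$. This trace is a combination of the coordinates of $\xi_4$ with $z=1$. On those coordinates $P$ acts trivially, because all $z_i$ lie in $\Rep G$. Lemma~\ref{lem:wick} gives
\begin{equation}\label{eq:first}
 24\,\omega\delta^{-a}c_a=3\,\kappa^*_{12}\kappa^*_{34}\,\phi_a+o(1).
\end{equation}

On the other hand, $24c_{a,b}=\Tr(W_0(L^\circ_{a,b})^4)$ by \eqref{eq:exp}. Equation \eqref{eq:moment} and Lemma~\ref{lem:wick} give
\[
 24\,\omega\delta^{-a}c_a=\omega^{-1}\sum_z\theta_z^{\pm1}d(z)\,\Tr\bigl((\phi^*\otimes1_z)P(\phi_a\otimes1_z)\bigr)+o(1).
\]
Here $P$ acts on $\Hom_\cZ(z,E^4z)$ as an average of pure braids in which the $E$-strands wind around $z$ and each other. For each braid, the sum over $z$ is a Kirby-colored unknot with framing $\pm1$. Blowing it down multiplies by $\sum_z\theta_z^{\pm1}d(z)^2=\omega$ and puts a full twist on the strands passing through it \cite[Ch.~II]{Tu}. What remains is a ribbon graph in which four $E$-strands join corresponding legs of $\phi_a$ and $\phi^*$. Crossings and framings are irrelevant in $\Rep G$, so its value is $\phi^*\phi_a$. Comparison with \eqref{eq:first} yields
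\begin{equation}\label{eq:GT}
 (3\kappa^*_{12}\kappa^*_{34}-\phi^*)\,\phi_a\longrightarrow0 .
\end{equation}

The functional in \eqref{eq:GT} vanishes on symmetric tensors. The tensor $\phi_a'$ is symmetric, since after applying $\Phi$ the operators at different positions commute and $\tr$ is a trace. On $\Ex(x^4)$ the functional takes the value
\[
 \sum_{\mu,\mu'}\tr\bigl(x^\mu x^\mu x^{\mu'}x^{\mu'}-x^\mu x^{\mu'}x^\mu x^{\mu'}\bigr)=\tfrac12\sum_{\mu,\mu'}\bigl\|[x^\mu,x^{\mu'}]\bigr\|_2^2,
\]
and on $\Ex(\bar x^4)$ it takes the same value. The left side of \eqref{eq:GT} is therefore $a$ times this number, which must vanish. Interchanging $X$ and $Y$ gives the statement for the $y^\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may assume that $h\ne0$. By \eqref{eq:moment} and Lemma~\ref{lem:wick}, the normalized trace of $(L^\circ_{a,b})^2$ tends to $\|P[\kappa]\|^2$. Since $\theta_E=1$, the coordinates with $z=1$ contribute $\|\kappa\|^2>0$. This proves (i).

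For (ii), let $e_p$ and $f_q$ be the joint spectral projections of the families $(x^\mu)$ and $(y^\mu)$. Here $p$ and $q$ run over finite $G$-invariant subsets of two dual real vector spaces. By \eqref{eq:comp},
\[
 \Phi(h_m)=\sum_{p,q}\langle p,q\rangle\,e_p\otimes1\otimes f_q .
\]
Let $\Lambda$ be the group generated by the numbers $\langle p,q\rangle$. Applying the faithful functor $\Phi$ shows that all the operators $x_i\cdot y_j$ commute and have spectrum in $\Lambda$. In particular $\chi(x_1\cdot y)\chi(x_2\cdot y)=\chi((x_1+x_2)\cdot y)$. This unitary fixes the cup, since $x_1+x_2$ annihilates it. So the reflection of $u=u_0\chi(h)$ is the unitary obtained by multiplying the reflection of $u_0$ by $\chi(\bar x\cdot y)$. Thus $u\in\cU$ and $u^{a,1}=u_0^{a,1}\chi(L_{a,1})$.

Suppose that $\chi^n=1$, and let $I$ be the group generated by the weights $p$. The object $\Phi X^a$ is graded by $I$, and $\chi(\langle p,q\rangle)$ depends only on $p$ modulo $nI$. The finite group $G'=\widehat{I/nI}\rtimes G$ acts on $\End(\Phi X^a)$. Its fixed points lie in $\End_\cC(X^a)$ and commute with $\chi(L_{a,1})$, so they belong to the relative commutant $R_a(u)$. An automorphism of a finite-dimensional $C^*$-algebra has nonnegative trace as a linear map. Averaging over $G'$ therefore gives
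\[
 \dim R_a(u)\ge\frac{\dim\End(\Phi X^a)}{|G'|}\ge\frac{\dim\End_\cC(X^a)}{|G'|}\ge\frac{\lambda^a}{\omega|G'|},
\]
where the last step is the Cauchy--Schwarz inequality.

Let $\Gamma$ be the adjacency matrix of the principal graph of $u$, and let $\varepsilon_*$ be the unit vector at the root. We have $\|\Gamma\|\le\delta$ and $\dim R_a(u)=\|\Gamma^a\varepsilon_*\|^2$. So along even $a$ the vectors $\delta^{-a}\Gamma^a\varepsilon_*$ converge in $\ell^2$ to a nonzero nonnegative eigenvector of $\Gamma^2$ with eigenvalue $\lambda$. The dimension vector on the even vertices has the same eigenvalue, and its entries are at least one. The ratio of the two vectors attains its maximum, so it is constant by the maximum principle. The dimension vector thus lies in $\ell^2$, and the graph is finite.
\end{proof}

\section{Tori of commuting squares}\label{sec:main}

Laurent's theorem says that an irreducible subvariety of $(\C^\times)^n$ in which torsion points are Zariski dense is a translate of a subtorus by a torsion point \cite{L}. For an irreducible real algebraic set $V$, let $\mathcal O(V)$ be the domain of complex-valued polynomial functions on $V$.

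\begin{lemma}\label{lem:laurent}
Consider a family of polynomial maps from $V$ to unitary groups, all of which take values of finite order on a Zariski dense set $S\subset V$. Regard their eigenvalues as elements of an algebraic closure of the fraction field of $\mathcal O(V)$. Then multiplicatively independent eigenvalues are algebraically independent over $\C$.
\end{lemma}
\begin{proof}
Let $\mu_1,\dots,\mu_n$ be eigenvalues. They and their inverses are integral over $\mathcal O(V)$. Adjoining them defines an irreducible variety $\widetilde V$ that is finite over the complexification of $V$, and the preimage of $S$ is Zariski dense in $\widetilde V$. The map $(\mu_j):\widetilde V\to(\C^\times)^n$ sends this preimage to torsion points. So the closure of its image is a torsion translate of a subtorus. If the $\mu_j$ are multiplicatively independent, this is all of $(\C^\times)^n$.
\end{proof}

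\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal R$ be the algebra of gauge-invariant complex polynomial functions on $\cU$. Since the gauge group is compact, $\mathcal R$ is finitely generated and separates orbits. Let $\mathcal F\subset\cU$ be the finite-depth locus. Its Zariski closure has finitely many irreducible components, and we construct one torus for each.

Fix a component $V$. It is gauge invariant because the gauge group is connected, and $\mathcal F\cap V$ is Zariski dense in it. Let $\mathcal R_V$ be the domain obtained by restricting $\mathcal R$ to $V$, and let $r$ be its dimension.

By Lemmas~\ref{lem:dec} and~\ref{lem:laurent}, the eigenvalues of all the $W_{a,b}$ on $V$ contain a maximal multiplicatively independent family $\mu_1,\dots,\mu_n$, which is finite and algebraically independent. Every eigenvalue has a positive power that is a Laurent monomial in the $\mu_j$. Choose a nonsingular point $u_0\in\mathcal F\cap V$, lying on no other component, with two further properties: some $r$ elements of $\mathcal R$ have independent differentials on $V$ at $u_0$, and near $u_0$ there is an analytic branch of $(\mu_1,\dots,\mu_n)$ with independent differentials. All these conditions hold outside a proper algebraic subset of $V$.

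Write $\mu_j=\mu_j(u_0)e^{it_j}$ with real analytic functions $t_j$. The map $(t_j)$ is a submersion. So each tangent vector $h$ to $V$ at $u_0$ is the velocity of an analytic curve in $V$ along which the $t_j$ are linear. Such a curve is exponential. Its frequencies include the numbers $dt_j(h)$ and lie in their rational span.

The harmonic tangent vectors to $V$ form a space $\mathfrak h$ of dimension at least $r$, since invariant functions have zero derivative along the orbit. By Proposition~\ref{prop:key}(i), the map $h\mapsto(dt_j(h))_j$ is injective on $\mathfrak h$. We can therefore choose $h\in\mathfrak h$ whose frequencies span a rational vector space $\Omega\subset\R$ of dimension at least $r$. Let $\Lambda$ be given by Proposition~\ref{prop:key}(ii). The connections $u_0\chi(h)$, for $\chi$ in the torus $\widehat\Lambda$, have finite depth at torsion points. These points are Zariski dense, so the whole family lies in the closure of $\mathcal F$. It is irreducible and contains $u_0$, so it lies in $V$.

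Apply Lemma~\ref{lem:laurent} on $\widehat\Lambda$ to the $W_{a,b}$ together with the coordinate characters. It shows that each eigenvalue of $W_{a,b}(u_0\chi(h))$ has a positive power of the form $\chi\mapsto\chi(\ell)$ with $\ell\in\Lambda$. Restricting to the curve $u_0e^{ith}$ shows that these elements $\ell$ span $\Omega$. The subgroup $\Lambda_1=\Lambda\cap\Omega$ is a direct summand of $\Lambda$. Choose a complement, and let $T\cong\widehat{\Lambda_1}$ be the torus of characters that are trivial on the complement.

Restriction to $T$ defines a homomorphism $\mathcal R_V\to\C[\Lambda_1]$. The elements $\ell$ above generate a subgroup of finite index in $\Lambda_1$. Each of them and its inverse is a root of the characteristic polynomial of a power of $W_{a,b}$ or $W_{a,b}^*$. Hence $\C[\Lambda_1]$ is finite over the image of $\mathcal R_V$. The image thus has dimension $\dim_\Q\Omega\ge r$. As $\mathcal R_V$ is a domain of dimension $r$, the homomorphism is injective.

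Let $u$ be any point of $V$. By lying over, there is a homomorphism $\chi:\Lambda_1\to\C^\times$ at which all invariants take the same values as at $u$. The numbers $\chi(\ell)$ are powers of eigenvalues of the unitaries $W_{a,b}(u)$. So they have modulus one, and $\chi\in T$. Since invariants separate orbits, $u$ is gauge equivalent to $u_0\chi(h)$. If $u$ has finite depth, the $\chi(\ell)$ are roots of unity for every such $\chi$, so $\chi$ has finite order. Finally, the finiteness of $\C[\Lambda_1]$ over $\mathcal R_V$ shows that each orbit arises from finitely many $\chi$. This proves (i) and (ii), with $w(\chi)=\chi(h)$.

For (iii), choose generators $f_1,\dots,f_l$ of $\mathcal R$ with algebraic coefficients. By \cite[Theorem~1.1]{BN}, a finite-depth square is defined over $\overline\Q$. Choosing bases of the multiplicity spaces by Gram--Schmidt then gives it a connection with algebraic entries. So each Laurent polynomial $f_j(u_0w(\gamma))$ takes algebraic values at all torsion points. Its coefficients are algebraic by finite Fourier inversion.

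Write $w(\gamma)=\sum_\alpha\gamma^\alpha q_\alpha$ with finitely many projections $q_\alpha$. Consider the following conditions on a connection $u'$ and projections $q_\alpha'$: the $q_\alpha'$ sum to one, and for all $\gamma$ the connection $u'\sum_\alpha\gamma^\alpha q_\alpha'$ is biunitary and has the same invariants $f_j$ as $u_0w(\gamma)$. These conditions define a nonempty semialgebraic set over $\overline\Q\cap\R$, which has an algebraic point by Tarski--Seidenberg. We replace the family by this pointwise isomorphic one. Let $K$ be generated by the entries of the finitely many $u'$ and $q_\alpha'$ and their complex conjugates. In path matrix units, three inclusions have coefficients $0$ and $1$, and the fourth is conjugation by the connection. This proves (iii).
\end{proof}

\section{Fields of definition, indices and Hadamard matrices}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
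Suppose that a finite-depth square is defined over a field of degree at most $n$. Passing to a connection requires only complex conjugates and a bounded number of square roots. So the characteristic polynomial of $W_{a,b}$ has coefficients in a field whose degree is bounded in terms of $n$ and the data. For fixed $a$ and $b$, its roots are then roots of unity of bounded order.

The square is isomorphic to some $\sq_i(\gamma)$. By the proof of Theorem~\ref{th:main}, powers of the eigenvalues of finitely many $W_{a,b}$ generate a subgroup of finite index in the character group of $\T^{r_i}$. Hence $\gamma$ has bounded order, which leaves finitely many possibilities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Otherwise some irreducible finite-depth square lies on a torus with $r_i>0$. The translate through this point of a nontrivial one-parameter subgroup is an exponential curve with a nonzero frequency. Multiplying by a one-parameter group of gauge transformations makes its velocity $h$ harmonic. Then $h\ne0$, and Section~\ref{sec:def} provides $G$, $\Phi$ and nonzero elements $x^\mu\in\End(\Phi X)$ whose two partial traces vanish.

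Irreducibility gives $\End(\Phi X)^G=\C$. So $G$ permutes the isomorphism classes of simple summands of $\Phi X$ transitively. It also permutes transitively the simple summands of the unit on either side of $\Phi X$. Let $n$ and $n'$ be the numbers of simple summands of $\Phi X$, counted with multiplicity, attached to a given summand of the left and of the right unit. If $n=1$ or $n'=1$, one of the partial traces is injective on $\End(\Phi X)$, which is impossible. Thus $n,n'\ge2$.

Let $c$ and $c'$ be the values of the two loops on a simple summand $S$. By transitivity they do not depend on $S$, so $\delta=nc=n'c'$. Their product is $d(S\bar S)$, the dimension of an object in a fusion category, and hence an algebraic integer. So $\lambda/(nn')$ is an algebraic integer, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:had}]
The connection of the spin model square is $H/\sqrt d$. The gauge group multiplies rows and columns by phases, so each orbit contains exactly one dephased matrix. In each family of Theorem~\ref{th:main}, the entries of the connection are Laurent polynomials with algebraic coefficients and constant modulus on the torus. Such a polynomial is a unit in the ring of Laurent polynomials, so it is a monomial. Dephasing preserves this form, which proves the first assertion. The second follows from Corollary~\ref{cor:index}, since the subfactor is irreducible of index $d$.
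\end{proof}

\end{document}
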